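# Lattès maps lie in the interior of the bifurcation locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $k\ge2$ and $d\ge2$, every Lattès map of degree $d$ on $\mathbb P^k$ has a neighbourhood consisting entirely of bifurcation parameters. This answers, in a stronger form, a question of Dujardin.

## 1. Introduction

Let $\mathcal H_d$ be the space of holomorphic endomorphisms of $\mathbb P^k$ of degree $d\ge 2$. Following Berteloot, Bianchi and Dupont [BBD], the *bifurcation locus* $\mathrm{Bif}\subset\mathcal H_d$ is the support of $dd^c$ of the sum of the Lyapunov exponents of the equilibrium measure. Maps outside $\mathrm{Bif}$ are *stable*. A *Lattès map* is an endomorphism of $\mathbb P^k=A/G$ induced by an affine map of a complex torus $A$, where $G$ is a finite group.

For $k=1$, stable maps are dense (Mañé–Sad–Sullivan, Lyubich). For $k\ge2$, Dujardin [Du] proved that $\mathrm{Bif}$ has nonempty interior; see also [BT, T, GT]. He asked whether there are open sets of bifurcations near every Lattès map. To my knowledge, the best previous results are the following.

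* Berteloot and Bianchi [BB] proved that $\mathrm{Bif}$ has full Hausdorff dimension near isolated Lattès maps.
* Biebler [Bi] proved that a Lattès map of $\mathbb P^2$ lies in the *closure* of the interior of $\mathrm{Bif}$ if its degree exceeds a bound depending on the torus.

**Theorem.** *Let $k\ge2$ and $d\ge2$. Every Lattès map in $\mathcal H_d$ lies in the interior of $\mathrm{Bif}$.*

This removes the restrictions on dimension and degree, and replaces the closure of the interior by the interior. Flexible Lattès maps are included. By [BBD], maps whose postcritical set is dense in $\mathbb P^k$ are therefore dense in a neighbourhood of every Lattès map.

**Method.** We start from the idea of Rong's classification [R]: the affine map must normalize one of a short list of crystallographic reflection groups. Hence an iterate is a homothety, and the critical and postcritical sets lift to hyperplanes in finitely many directions.

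A perturbation then lifts to a meromorphic vector field on the torus. Unless the perturbation is tangent to the Lattès family, this field has poles that cannot be cancelled (§3). We use the poles twice.

1. They let us correct the drift of the direction of a curve. As a result, the postcritical set of a nearby stable map contains no curve in a generic direction (§5). The idea of correcting the drift is due to Biebler, who builds a special perturbation for the purpose.
2. They make pieces of the postcritical set that are nearly parallel to a mirror move arbitrarily fast with the parameter (§§6–7).

**Facts used from stability theory.** Write $P(f)=\bigcup_{m\ge1}f^m(\mathrm{Crit}f)$, and let $J^*(f)$ be the support of the equilibrium measure.

**(S1)** [BBD] If $f$ is stable and a repelling periodic point $p(f)\in J^*(f)$ lies in $f^m(\mathrm{Crit}f)$, then this relation persists for all nearby maps.

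**(S2)** [Du, §2.2] A repelling cycle in $J^*$ stays in $J^*$ under small perturbations.

## 2. The crystallographic structure

Fix a Lattès map $f_0$, with $f_0\pi=\pi L_0$, where $\pi:A=V/\Lambda\to A/G=\mathbb P^k$. We also write $\pi$ for the map on $V=\mathbb C^k$. We may assume that $G$ contains no translations. By [KTY] for $k=2$ and [AL1, AL2] in general, $G$ fixes a point and is one of the following irreducible reflection groups:

* $S_{k+1}$ acting on $\{\sum x_i=0\}\subset E^{k+1}$, with $E$ an elliptic curve;
* $G(m,1,k)$ acting on $E^k$, with $m\in\{2,3,4,6\}$;
* $G(4,2,2)$, with $\Lambda=\mathbb Z[i]^2+\mathbb Z\frac{1+i}2(1,1)$.

Fix a $G$-invariant Hermitian product. A *mirror* is the fixed hyperplane of a reflection of $\Gamma=\Lambda\rtimes G$. A *wall* is any affine hyperplane parallel to a mirror. We use the same words for their images in $A$, which are translates of subtori.

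Let $M$ be the union of the mirrors and $D=\pi(M)$. Stabilizers are generated by reflections, so $\pi$ is locally invertible off $M$. Also $L_0M\subset M$ and $P(f_0)\subset D$.

The linear part of $L_0$ normalizes $G$. By Schur's lemma it is $\sqrt d$ times a unitary map, and it has a scalar power. Moreover $L_0$ maps the finite set $A^G$ into itself. So, for a suitable origin and a suitable $N$,
$$L:=L_0^N:z\mapsto az .$$
Put $F=f_0^N$. We have $\operatorname{dist}(Lz,M)\le|a|\operatorname{dist}(z,M)$, and the same holds for the mirrors of any one direction.

A mirror direction has *order two* if exactly one reflection of $G$ fixes it pointwise. The list gives two further properties.

**(P1)** *Every mirror direction is oblique (neither parallel nor orthogonal) to a direction of order two.*

If all reflections have order two, this follows from irreducibility. For $G(m,1,k)$ with $m\ge3$, use the directions $x_i=\zeta x_j$ with $\zeta^m=1$.

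**(P2)** *$L_0^2$ has degree $d^{2(k-1)}$ on every wall in $A$.*

It suffices to see that a wall and its image under $L_0^2$ have equal volume. In the first two cases there are at most two $G$-orbits of mirror directions, so $L_0^2$ preserves each orbit. In the last case all six mirror subtori have the same volume.

Fix $\delta\in(0,1/100)$ so small that distinct parallel mirrors are more than $10\delta$ apart and

**(P3)** *every unit ball in a wall $J$ contains a point at distance $>10\delta$ from all mirrors not parallel to $J$.*

This is possible by a volume count. Replace $N$ by a multiple so that $|a|\delta>1000$. A point of a wall $J$ is *clear* if it is at distance $>5\delta$ from all mirrors not parallel to $J$.

## 3. First-order deformations

To a tangent vector $\dot h\in T_F\mathcal H_{d^N}$ we associate the $\Gamma$-invariant meromorphic vector field
$$Y=D(\pi\circ L)^{-1}(\dot h\circ\pi),$$
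and we identify $\dot h$ with $Y$. The field associated in the same way with the induced variation of $F^j$ is
$$Y_j=\sum_{0\le i<j}(L^i)^*Y,\qquad (L^*Y)(z)=a^{-1}Y(az).$$
Its poles lie in $L^{-j}M$.

Near a generic point of a mirror of order $m$, the map $\pi$ is $(w,y)\mapsto(w^m,y)$, where $w$ is the normal coordinate. So if $L^jJ$ is such a mirror, the polar part $\operatorname{pol}_JY_j$ is normal to $J$ and has order at most $m-1$. Its coefficients are meromorphic functions on $J$.

Call $y\in J$ *typical* if $L^iy$ is clear for infinitely many $i$ and stays at distance $\ge c(y)/(1+i)$ from the mirrors not parallel to $J$. Almost every point is typical, by (P3), Lebesgue's density theorem and the Borel–Cantelli lemma.

At a typical point, the coefficients of $\operatorname{pol}_J(L^i)^*Y$ are $O(|a|^{-2i}(1+i)^C)$. Thus
$$\varphi_J=\lim_j\operatorname{pol}_JY_j$$
exists coefficientwise almost everywhere, and
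$$\varphi_J=\operatorname{pol}_JY_j+(L^j)^*\varphi_{L^jJ}.\tag{1}$$

If $L^jy$ is clear, the same bounds hold for $i<j$ on the ball $B(y,3\delta|a|^{-j})\subset J$. Dominated convergence gives:

**(U)** *If $y$ is typical and $j\to\infty$ through clear times, then $\operatorname{pol}_JY_j\to\varphi_J(y)$ uniformly on $B(y,3\delta|a|^{-j})$.*

### The Lattès family

Let $\beta:V\to V$ be a small real-linear map commuting with $G$ and $a$. The lattices $(\mathrm{id}-\beta)\Lambda$ give a holomorphic family of tori on which $G$ and $L$ act. Their quotients by $G$ form a smooth deformation of $\mathbb P^k$, which is trivial by rigidity of $\mathbb P^k$.

Allowing also conjugation by $\mathrm{PGL}_{k+1}$, we obtain a holomorphic family of pairs $(\pi',F')$ with $F'\pi'=\pi'L$. Restrict it to a submanifold complementary to the kernel of the differential of $F'$ at the base point. Its image is a germ of submanifold $\mathcal L\ni F$.

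**Lemma 1.** *$Y\in T_F\mathcal L$ if and only if $\varphi_J=0$ for every wall $J\not\subset M$.*

*Proof.* A tangent vector to $\mathcal L$ has the form $Y=L^*Z-Z$, where $Z=D\pi^{-1}\dot\pi$ has poles only on $M$ and periodic polar parts. Then $Y_j=(L^j)^*Z-Z$, so $\varphi_J=0$ for $J\not\subset M$.

Conversely, assume this vanishing. Given $p\in A$, choose $q\notin M$ and $j$ with $L^jq=p$. Let $Z_p$ be the push-forward by $L^j$ of the germ of $-Y_j$ at $q$. By (1), its polar part along each wall $J$ through $p$ is $\varphi_J$. So the germs $Z_p$ form Cousin data on $A$.

Since $H^1(A,\mathbb C)\to H^1(A,\mathcal O)$ is onto, there is a meromorphic field $Z$ on $V$ with these polar parts and with constant periods $Z(z+\lambda)-Z(z)=\beta(\lambda)$. Average so that $Z$ is $G$-invariant, and extend $\beta$ real-linearly. Then $\beta$ commutes with $G$.

By (1), $Y-Z+L^*Z$ is holomorphic. It has constant periods, so it is affine. Its linear part $z\mapsto a^{-1}\beta(az)-\beta(z)$ is also antilinear, hence zero. Its constant part is $G$-invariant, hence zero. Thus $Y=Z-L^*Z$, and $\beta$ commutes with $a$.

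The deformation $(\mathrm{id}-t\beta)\Lambda$ gives a field $Z_1=D\pi^{-1}\dot\pi$ with the same periods as $Z$. By the bound on the pole orders, $D\pi(Z-Z_1)$ is holomorphic. It is invariant, so it descends to a holomorphic vector field on $\mathbb P^k$. Hence $Y\in T_F\mathcal L$. ∎

Given a direction $H$ of order two, use orthogonal coordinates $z=(x,y)\in\mathbb C\times H$, and call the walls parallel to $H$ *horizontal*. Poles along horizontal walls are simple. For such a wall we regard $\varphi_J$ as a scalar function: the limit of the residues $r_j$ of the $x$-component $Y_j^x$.

**Lemma 2.** *Let $J$ be horizontal. Either $\varphi_J$ is constant almost everywhere, or it is essentially unbounded and all its level sets are null.*

*Proof.* If no iterate of $J$ is a mirror, then $\varphi_J=0$. Otherwise $L^{j+p}J=L^jJ$ in $A$ for some $j,p\ge1$. Choose an affine map $T:J\to J$ with $L^jT=L^{p+j}$. It preserves Haar measure. By (1), the function $\varphi_J-a^{-2pm}\varphi_J\circ T^m$ is meromorphic for each $m\ge1$.

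If $\varphi_J$ is essentially bounded, this function is constant. If $\varphi_J$ has a level set of positive measure, it is constant for some $m$, by Poincaré recurrence. In both cases, subtracting a constant from $\varphi_J$ gives a function $\psi$ with $\psi=a^{-2pm}\psi\circ T^m$. Since $T$ preserves measure, $\psi=0$ almost everywhere. ∎

**Lemma 3.** *For every direction $H$ of order two there are $\dot f\in T_{f_0}\mathcal H_d$ and a horizontal wall $J\not\subset M$ such that the induced variation $\widetilde Y$ of $F$ has nonconstant $\widetilde\varphi_J$.*

*Proof.* With $X=D(\pi L_0)^{-1}(\dot f\circ\pi)$ we have $\widetilde\varphi_J=\sum_{i\ge0}\operatorname{pol}_J(L_0^i)^*X$.

Take a horizontal $J\not\subset M$ that eventually maps into $M$. Let $J_1$ be its last $L_0$-iterate that is not a mirror, and put $J_2=L_0J_1$. Both directions have order two. Suppose that $\widetilde\varphi_J$, and hence $\widetilde\varphi_{J_1}$, is constant for every $\dot f$.

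An element of $G$ acting on $J_i$ as a translation is either the identity or the unique reflection in that direction. So among the nonzero translations $v$ of $J_i$, the identity $\pi(z+v)\equiv\pi(z)$ holds for at most one on $J_1$ and for none on $J_2$.

Suppose first that $L_0$ is not injective on $J_2$, and let $v\ne0$ be a translation of $J_2$ in its kernel. Take $\dot f=Z\circ f_0$, where $Z$ is a holomorphic vector field on $\mathbb P^k$ with lift $\widehat Z$. Then $X=L_0^*\widehat Z$, so $\sum_{i\ge0}\operatorname{pol}_{J_2}(L_0^i)^*\widehat Z$ is constant. The terms with $i\ge1$ are $v$-invariant, hence so is the term with $i=0$. But for generic $z\in J_2$ we can choose $Z$ to vanish at $\pi(z)$ and be transverse to $D$ at $\pi(z+v)$. This is a contradiction.

Otherwise, by (P2), $L_0$ has degree at least $4$ on $J_1$. Choose $v$ in its kernel with $\pi(z+v)\not\equiv\pi(z)$ on $J_1$. As before, $\operatorname{pol}_{J_1}X$ is $v$-invariant for every $\dot f$. This is impossible, because the values of $\dot f$ at two distinct points can be prescribed freely. ∎

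**Lemma 4.** *Let $Y\notin T_F\mathcal L$. There is a direction $H$ of order two, with subtorus $B\subset A$, such that the following hold.*

*(a) There are a wall $J_0$ oblique to $H$, an integer $j_0$ and $v\in B\cap\ker L^{j_0}$ such that neither $J_0$ nor $J_0+v$ is a mirror, and*
$$\Theta=Y_{j_0}-Y_{j_0}(\cdot+v)$$
*has a pole along $J_0$.*

*(b) There is an integer $R$ with the following property. Let $J$ be horizontal, with $L^RJ\not\subset M$ and $L^lJ\subset M$. Then the constant term $b(y)$ of the Laurent expansion of $Y^x_l$ along $J$ has a pole in every ball of radius $\delta/4$ in $J$.*

*Proof.* (a) By Lemma 1, choose $J_0\not\subset M$ with $\varphi_{J_0}\ne0$. Choose $H$ by (P1).

Since $B$ is transverse to $J_0$, there is $i$ such that every wall parallel to $J_0$ has a translate by $B\cap\ker L^i$ that is not a mirror. So for each $j>i$ there is $v_j\in B\cap\ker L^j$ with $L^{j-i}(J_0+v_j)\not\subset M$.

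Along $J_0+v_j$, the polar part of $Y_j$ is that of $(L^{j-i})^*Y_i$, which tends to $0$ in measure. Along $J_0$ it tends to $\varphi_{J_0}\neq0$. Take $j_0=j$ large and $v=v_j$.

(b) By obliqueness, $\Theta^x$ has a pole along $J_0$. The horizontal walls in $A$ cut out pairwise disjoint nonempty divisors on $J_0$. Only finitely many of these lie in a given proper analytic subset. So, with finitely many exceptions, each horizontal wall $S$ contains a point $z$ such that $z,z+v\notin M$ and $\Theta^x|_S$ has a pole at $z$.

The walls $L^iJ$ with $i\le R$ are distinct in $A$, since they are not mirrors but eventually map to mirrors. If $R$ is large, independently of $J$, we can thus choose $i\le R-j_0$ such that $S=L^iJ$ is not exceptional and $L^i$ maps every ball of radius $\delta/4$ in $J$ onto $S$.

Let $b'$ be the constant term of $Y^x_{l-i}$ along $S$. Then
$$b=Y_i^x|_J+a^{-i}b'\circ L^i,\qquad b'-b'(\cdot+v)=\Theta^x|_S .$$
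The field $Y_i$ is holomorphic at all $L^i$-preimages of $z$ and $z+v$. If $b$ had no pole in the ball, $b'$ would be holomorphic at both $z$ and $z+v$. This contradicts the choice of $z$. ∎

## 4. A sequence of stable maps

Suppose from now on that the theorem fails, so that there are stable maps $f_n\to f_0$. By Lemmas 1 and 3, $\{f:f^N\in\mathcal L\}$ is a proper analytic subset near $f_0$. Stability is open, so we may assume $f_n^N\notin\mathcal L$.

In a chart, and along a subsequence, write
$$f_n^N=F_n+\eta_n(Y+o(1)),\qquad F_n\in\mathcal L,\quad 0<\eta_n\to0,\quad Y\notin T_F\mathcal L .$$
We may also assume that $\eta_na^{2t_n}\to\eta_*\in\mathbb C^*$ for some integers $t_n$.

Take $H$ and $R$ from Lemma 4, and then $\dot f$ from Lemma 3. Choose $0<\sigma_n\le\eta_n^2$ so that $f_{n,\lambda}=f_n+\lambda\dot f$ is stable for $|\lambda|<\sigma_n$. We abbreviate $h=f_{n,\lambda}^N$ and $\eta=\eta_n$.

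For the $n$-th map we use the projection $\pi_n$, the lattice and the mirrors of $F_n$. These converge to those of $F$, and the mirror directions do not change. We freely translate by lattice vectors and pass to subsequences. Locally uniformly off $L^{-j}M$,
$$h^j\pi_n(z)=\pi_n\big(a^j(z+\eta Y_j(z)+o(\eta))\big).\tag{2}$$

**Lemma 5.** *(a) Let $p\notin D$ be a repelling periodic point of $f_0$. For stable $f$ near $f_0$, its continuation $p(f)$ is not in $P(f)$.*

*(b) Let $K\subset\mathbb P^k\setminus D$ be compact. For stable $f$ near $f_0$, no point of $P(f)$ has its whole $f^N$-orbit in $K$.*

*Proof.* (a) Recall that $J^*(f_0)=\mathbb P^k$. By (S1), (S2) and analytic continuation, a relation $p(f)\in f^m(\mathrm{Crit}f)$ would persist up to $f_0$. But $P(f_0)\subset D$.

(b) Suppose $(z_i)$ is such an orbit, with $z_0\in f^m(\mathrm{Crit}f)$. In the flat metric of $\mathbb P^k\setminus D$, the map $F$ is locally a similarity of ratio $|a|$. So there are a small $r>0$ and a connected neighbourhood $\mathcal N$ of $f_0$, depending only on $K$, with the following property. For $f,f'\in\mathcal N$, the map $f'^N$ has $\frac12$-Lipschitz inverse branches $B(z_{i+1},r)\to B(z_i,r/2)$, holomorphic in $f'$.

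The compositions of these branches converge to a holomorphic map $\chi:\mathcal N\to\mathbb P^k\setminus D$ with $\chi(f)=z_0$. The analytic relation $\chi(f')\in f'^m(\mathrm{Crit}f')$ holds at $f$ and fails at $f_0$.

Fix a finite $r/4$-dense set of repelling periodic points of $f_0$ outside $D$, and shrink $\mathcal N$ accordingly. Pulling back their continuations by the inverse branches gives holomorphic maps converging to $\chi$. By Hurwitz's theorem, one of these periodic points is postcritical for some $f'$ arbitrarily close to $f$. This contradicts (a). ∎

## 5. Diophantine directions

Let $\Lambda^*=\{m:\operatorname{Re}\langle\Lambda,m\rangle\subset\mathbb Z\}$. Call $\xi\in V$ *Diophantine* if there are $c,s>0$ with $|\langle\xi,m\rangle|\ge c|m|^{-s}$ for all $m\in\Lambda^*\setminus0$. Almost every vector is Diophantine, and Diophantine vectors are transverse to all mirrors. Fix a Diophantine unit vector $\xi$.

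**Lemma 6.** *Let $q\in A\setminus M$ and $r>0$. There is $C$ such that the following holds for all small $\rho$, with $j=\lceil C\log(1/\rho)\rceil$. For every $z\in A$ and every $q'$ near $q$, some $|t|<r$ satisfies*
$$L^j(z+t\xi)\in B(q',\rho),\qquad \operatorname{dist}(L^i(z+t\xi),M)\ge1/j\quad(0\le i\le j).$$

*Proof.* Let $\psi\ge0$ be a smooth bump of integral $1$ supported in $B(q',\rho)$. Let $0\le\chi\le1$ be smooth, equal to $1$ on the $1/j$-neighbourhood of $M$, and supported in its $2/j$-neighbourhood. We choose them so that their derivatives of each order are polynomially bounded in $1/\rho$ and $j$.

Write $\mathbb E$ for the average over the points $z+t\xi$ with $|t|<r$. Expand $\mathbb E[(\chi\circ L^i)(\psi\circ L^j)]$ in Fourier series, with indices $m$ for $\chi$ and $m'$ for $\psi$.

* The terms with $m'=0$ sum to $\mathbb E[\chi\circ L^i]$. This is $O(j^{-2})$, by transversality of $\xi$.
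* The terms with $m+\bar a^{j-i}m'=0$ sum to $\int\chi\cdot\psi\circ L^{j-i}$. This vanishes if $|a|^{j-i}\le cj$, since $q\notin M$. Otherwise the fibres of $L^{j-i}$ project, transversally to each mirror, to lattices of mesh $O(1/j)$. So the integral is $O(j^{-2})$.
* Every other term has frequency $\omega=a^i\langle\xi,m\rangle+a^j\langle\xi,m'\rangle$ in $t$, and average $O(1/|\omega|)$.

The term $m=m'=0$, counted twice, is also $O(j^{-2})$.

In the third case put $Q=1+|m|+|m'|$. If $|a|^{j-i}\ge C'Q^{s+1}$ with $C'$ large, the second summand of $\omega$ dominates. If not, apply the Diophantine inequality to $m+\bar a^{j-i}m'$. Either way $|\omega|\ge c|a|^jQ^{-s'}$ for a fixed $s'$. These terms therefore contribute $O(|a|^{-j}(j/\rho)^{C''})$, with $C''$ independent of $C$.

For $C$ large we get $\sum_{i\le j}\mathbb E[(\chi\circ L^i)(\psi\circ L^j)]=o(1)$. Similarly $\mathbb E[\psi\circ L^j]=1+o(1)$. So at some point $\psi\circ L^j>0$ and $\sum_i\chi\circ L^i<1$. ∎

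**Lemma 7.** *There is $r>0$ with the following property. For every $z\in V$ and every unit vector $e\perp\xi$, there are $|t|<r/4$ and $j\ge1$ such that on $\overline B(z+t\xi,4r|a|^{-j})$ the map $L^j$ avoids $M$ and*
$$\operatorname{Re}\langle DY_j\,\xi,e\rangle<0 .$$

*Proof.* Let $e_0$ be the unit normal of the wall $J_0$ of Lemma 4(a). Since $G$ is irreducible and preserves $Y$, we may replace $(J_0,v)$ by one of its finitely many $G$-images and assume $\langle e_0,e\rangle\ne0$.

By (P3) and a nested-ball construction, the points of $J_0$ whose orbits stay at a positive distance from the nonparallel mirrors are dense in $J_0$. Choose such a point $q$ at which the leading polar coefficient of $\Theta$ is nonzero. The orbits of $q$ and $q+v$ merge after $j_0$ steps, and neither point is in $M$.

Let $p\in\{q,q+v\}$. For small $\zeta$ in the cone $|\langle\zeta,e_0\rangle|>|\zeta|/2$, Taylor expansion of the polar coefficients gives, uniformly in $i$,
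$$DY(L^ip+\zeta)\xi=Q_i(\zeta)e_0+O(1).$$
Here $Q_i$ is a sum of homogeneous rational functions of degrees $-6,\dots,-1$, with bounded coefficients. Put $Q^p(\zeta)=\sum_{i\ge0}Q_i(a^i\zeta)$. When $|a^T\zeta|$ is small and bounded below,
$$DY_T(p+\zeta)\xi=Q^p(\zeta)e_0+O(T).$$

The difference $Q^q-Q^{q+v}$ gives the part of negative degree of $D\Theta\,\xi$ at $q$, which is nonzero. Choose $p$ with $Q^p\ne0$, and let $Q$ be the homogeneous part of $Q^p$ of lowest degree.

Choose a small $\zeta_0$ and $r>0$ such that $\overline B(\zeta_0,5r)$ lies in the cone and $|Q/Q(\zeta_0)-1|<1/2$ on it. Multiplying $\zeta_0$ by a phase, which does not affect $r$, we arrange that $Q(\zeta_0)\langle e_0,e\rangle<0$.

Put $\rho=|a|^{-T}$, with $T$ large. On $B(p+\rho\zeta_0,5r\rho)$, the map $L^T$ avoids $M$ and $\operatorname{Re}\langle DY_T\xi,e\rangle\le-c/\rho$.

Apply Lemma 6 to the target $B(p+\rho\zeta_0,r\rho)$. It gives $|t|<r/4$ and a time $j'=O(\log(1/\rho))$. Set $j=j'+T$. Since $|DY(z')|\le C\operatorname{dist}(Lz',M)^{-C}$, the first $j'$ steps contribute only a power of $\log(1/\rho)$ to $DY_j$ on the ball in the statement. This is negligible compared with $c/\rho$. ∎

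**Proposition 8.** *There is no sequence of holomorphic discs $c_n:\mathbb D\to V$, with $\pi_nc_n(\mathbb D)\subset P(f_{n,\lambda_n})$, converging to a disc $c$ whose tangent vector $c'(0)$ is Diophantine.*

*Proof.* Let $\xi$ be the normalized tangent vector, and take $r$ from Lemma 7. An *$\varepsilon$-disc* is a map $t\mapsto z+t\xi+b(t)$ on $|t|<r$, with $b\perp\xi$, $b(0)=0$ and $|b'|\le\varepsilon$.

By compactness of the set of pairs $(z\bmod\Lambda,e)$, finitely many pairs $(t,j)$ suffice in Lemma 7, with uniform strict inequalities. By (2), the image under $h^j$ of the subdisc $|t'-t|\le2r|a|^{-j}$ has slope
$$b'+\eta\big(\operatorname{pr}_{\xi^\perp}DY_j\xi+O(\varepsilon)+o(1)\big).$$
Fix $\varepsilon$ small. For large $n$, this image is then a graph over a disc of radius $>r$ and stays uniformly away from $M$. The vector in parentheses has real scalar product $\le-c$ with $e$.

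We claim that for large $n$ and every $\varepsilon$-disc, some choice of $e$ makes the new slope $\le\varepsilon$. Otherwise take a convergent sequence of counterexamples, with $b_n\to b$. If $|b'|<\varepsilon$ on $|t|\le r/2$, any $e$ works for large $n$. If not, the maximum principle gives $b'\equiv\varepsilon e$ for a unit vector $e$, and this $e$ decreases the slope. This proves the claim.

For large $i$, the curve $L^ic$ contains an $\varepsilon/2$-disc. One further step as above takes a subdisc of it off $M$. By (2), $P(f_{n,\lambda_n})$ therefore contains the projection of an $\varepsilon$-disc for large $n$.

Iterating the claim gives nested compact subdiscs. Their common point has an $h$-orbit that returns, at bounded intervals, to a fixed compact subset of $\mathbb P^k\setminus D$. Since $F(D)\subset D$, the whole orbit lies in a fixed compact subset of $\mathbb P^k\setminus D$. This contradicts Lemma 5(b). ∎

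A *graph* of index $n$ consists of an affine map $\lambda(\tau)=\lambda_0+\sigma\tau$ from $\mathbb D$ into $\{|\lambda|<\sigma_n\}$, with $\sigma>0$, and a holomorphic function $x=\gamma(\tau,y)$ on $\mathbb D\times B(c,r)$, such that
$$\pi_n(\gamma(\tau,y),y)\in P(f_{n,\lambda(\tau)}).$$

**Corollary 9.** *Every locally uniform limit of graphs, as $n\to\infty$, is independent of $\tau$ and affine in $y$. Moreover, there is $\theta\in(0,|a|^{-R-2})$ such that no limit has slope $\|D_y\gamma\|=\theta$.*

*Proof.* Suppose $\partial_\tau\gamma\not\equiv0$. Then $(\tau,y)\mapsto(\gamma,y)$ is locally invertible somewhere, and its image there contains a lift of a repelling periodic point $p\notin D$ of $f_0$. For large $n$, the equation $\pi_n(\gamma_n,y)=p(f_{n,\lambda(\tau)})$ has a solution. This contradicts Lemma 5(a).

If $\gamma$ is not affine, the tangent vectors of its graph cover an open subset of $V$. One of them is Diophantine, contradicting Proposition 8.

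On a hyperplane of slope $\theta$, parametrized by $y$, the form $\langle\cdot,m\rangle$ with $m=(m_1,m_2)$ has norm at least $\big||m_1|\theta-|m_2|\big|$. By Borel–Cantelli, for almost every $\theta\in(0,1)$ this is at least $c|m|^{-2k-1}$ for all $m\in\Lambda^*\setminus0$. For such $\theta$, Borel–Cantelli again shows that every hyperplane of slope $\theta$ contains a Diophantine direction. Proposition 8 excludes this. ∎

## 6. Plaques and passages near a mirror

Write the horizontal mirrors as $\{x\in\Sigma\}$. The set $\Sigma\subset\mathbb C$ is $10\delta$-separated and $a\Sigma\subset\Sigma$.

Near a clear point $(x_0,c)$ with $x_0\in\Sigma$, the functions $u=(x-x_0)^2$ and $y$ give local coordinates on $\mathbb P^k$. A *$u$-graph* is defined like a graph, by an equation $u=u(\tau,y)$ on $\mathbb D\times B(c,\delta)$ in such coordinates.

The *size* of a graph is $|\partial_\tau\gamma(0,c)|$. Its *distortion* is the diameter of the image of a holomorphic branch of $\log\partial_\tau\gamma$. We use the same terms for $u$-graphs.

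A *plaque* is a graph on $\mathbb D\times B(c,\delta)$ of size $\le1$ and distortion $\le1$ such that
$$\|D_y\gamma(0,\cdot)\|\le\theta,\qquad\operatorname{dist}(a^R\gamma(0,c),\Sigma)>\delta/|a| .$$
Let $S_n\in[0,1]$ be the supremum of the sizes of the plaques of index $n$, with $S_n=0$ if there are none. The contradiction will come from enlarging a plaque of nearly maximal size.

**Lemma 10.** *Let $\gamma_n$ be graphs on $\mathbb D\times B(c,r)$ with sizes $s_n$, distortion $\le3$ and $\sigma=o(s_n)$. Assume that they converge to a limit $\gamma$ of slope $<\theta$.*

*(a) Unless $\gamma$ is a constant $x$ with $a^lx\in\Sigma$ for some $l$, we have $S_n/s_n\to\infty$.*

*(b) If $r=\delta$, $\gamma\equiv x$ and $\operatorname{dist}(a^{j+R}x,\Sigma)>\delta/|a|$ for some $j\ge1$, then $S_n\ge s_n$ for large $n$.*

*Proof.* Suppose that $j\ge1$ and $y\in B(c,r/20)$ satisfy
$$|a|^jr>100,\qquad a^j(\gamma(y),y)\text{ is clear},\qquad \operatorname{dist}(a^{j+R}\gamma(y),\Sigma)>\delta/|a| .$$
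Since $\theta<|a|^{-R-2}$, the image of the limit hyperplane avoids $M$ over $B(a^jy,2\delta)$. So $h^j$ produces graphs over $B(a^jy,\delta)$, with $\tau$-derivative
$$a^j(1+o(1))\partial_\tau\gamma_n+O(\sigma).$$
Replace $\tau$ by $\tau/10$. By the Schwarz lemma, the result is a plaque for large $n$. Its size is at least $|a|^js_n/1000$.

In (b), such a point $y$ exists by (P3).

In (a) we need arbitrarily large $j$. If $\gamma\equiv x$ and $x$ never lands in $\Sigma$, then $\operatorname{dist}(a^ix,\Sigma)>\delta/|a|$ infinitely often, because smaller distances are multiplied by $|a|$. Then use (P3).

If $\gamma$ is nonconstant and $j$ is large, first choose $y\in B(c,r/40)$ with $\operatorname{dist}(a^{j+R}\gamma(y),\Sigma)>2\delta$. Then use (P3) to move $y$ by at most $|a|^{-j}$ and make its image clear. This changes $a^{j+R}\gamma(y)$ by at most $|a|^R\theta<\delta$. ∎

Let $\mathcal E$ be the countable set of numbers $\eta_*^{-1}a^{2i}(x-x')^2$, with $i\in\mathbb Z$ and $x,x'\in\Sigma$.

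**Lemma 11.** *There is $c_0>0$ with the following property. Consider a sequence of $u$-graphs with sizes $\nu$, distortion $\le1$, $\sigma=o(\nu)$, and $U:=\eta+\sup|u|\to0$. Then*
$$\limsup S_nU/\nu\ge c_0 .$$
*If moreover $u=\eta a^{2j_n}(\zeta+o(1))$ uniformly, with $j_n\to\infty$ and $\zeta\notin\mathcal E$, then this limsup is infinite.*

*Proof.* Fix $\vartheta>0$ with $2|a|\sqrt\vartheta<\delta\theta$. Starting from $u_0=u$, we iterate along the horizontal mirrors. By (P3), choose each new centre to be clear and within distance $1$ of the image of the previous centre.

In the corresponding coordinates,
$$h(u,y)=(a^2u+E_1,\ ay+E_2).$$
The functions $E_1,E_2$ and their derivatives in $(u,y)$ are $O(\eta)$, and the $\lambda$-derivatives of all these are $O(1)$. The bounds are uniform over clear centres.

As long as $|u_i|\le\vartheta$, the image contains a $u$-graph $u_{i+1}$, defined even over the ball of radius $2\delta$, and
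$$u_{i+1}(\tau,y')=a^2u_i(\tau,y'/a)+O(\eta).\tag{3}$$
Let $y=y(\tau,y')$ be the actual preimage of $y'$. Differentiation gives
$$\partial_\tau u_{i+1}(\tau,y')=m_i\,\partial_\tau u_i(\tau,y)+O(\sigma),\qquad m_i=a^2+\partial_uE_1-D_yu_{i+1}\,\partial_uE_2 .$$

Let $\nu_i$ be the size of $u_i$. While the distortion is at most $3$, Cauchy's estimates give $m_i=a^2+O(\eta)$. They also show that $\partial_\tau m_i$ and $\partial_\tau y$ are $O(\eta\nu_i+\sigma)$.

Let $\alpha_i$ and $\beta_i$ be the maximal oscillations of $\log\partial_\tau u_i$ in $\tau$ and in $y$ respectively. Each step uses only a concentric subball of relative radius $<1/10$. Hence
$$\beta_{i+1}\le\tfrac12\beta_i+C(\eta+\sigma/\nu_i),\qquad \alpha_{i+1}\le\alpha_i+C(\eta\nu_i+\sigma/\nu_i).$$
The $\nu_i$ grow geometrically and are bounded. Thus $\sum(\eta\nu_i+\sigma/\nu_i)=o(1)$, and by induction the distortion stays $\le2+o(1)$. It also follows that
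$$\nu_i\ge c\,\nu\,|a|^{2i}e^{-C\eta i}.$$

So there is a first time $T$ with $\sup|u_T|>\vartheta$. By (3), $|a|^{2T}\ge c/U$. The lower bound for $\nu_i$ increases with $i$, and $\eta\log(1/U)\to0$. Therefore $\nu_T\ge c\nu/U$.

The functions $u_T$ are bounded by $2|a|^2\vartheta$ over the ball of radius $2\delta$. Let $u_\infty$ be a limit. It is nonzero: either it has nonzero $\tau$-derivative, or $\nu_T\to0$ and the convergence is uniform over the ball of radius $\delta$.

Apply Corollary 9 to the graphs $x=x_0+\sqrt{u_T}$ near a point where $u_\infty\ne0$. It shows that $u_\infty$ is the square of an affine function of $y$. By the choice of $\vartheta$, this affine function has slope $<\theta$.

If it is nonconstant, apply Lemma 10(a) on a small ball. If it is constant, it is nonzero and smaller than $\delta|a|^{-R-2}$ in modulus, so Lemma 10(b) applies. In both cases $S_n\ge c\nu_T$ along a subsequence. This proves the first assertion.

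Under the additional hypothesis, (3) gives $u_T=\eta a^{2(j_n+T)}(\zeta+o(1))$. So $u_\infty\equiv\eta_*a^{2i}\zeta$ for some $i\in\mathbb Z$. Since $\zeta\notin\mathcal E$, the point $x_0+\sqrt{u_\infty}$ never lands in $\Sigma$. Lemma 10(a) gives the second assertion. ∎

**Lemma 12.** *Let $J$ be horizontal and $s_n>0$. Let $\Phi\ge0$ be measurable and essentially unbounded on a ball of $J$. Suppose that for almost every $y$ with $\Phi(y)>0$ there are $j_n\to\infty$ and $u$-graphs as in Lemma 11 with*
$$u=2\eta a^{2j_n}(\varphi_J(y)+o(1)),\qquad \nu\ge\Phi(y)\,\eta s_n|a|^{2j_n}.$$
*Then $\limsup S_n/s_n=\infty$.*

*Proof.* We have $\nu/U\ge s_n\Phi(y)/(2|\varphi_J(y)|+1)$ for large $n$. If $\varphi_J$ is constant, take $\Phi(y)$ arbitrarily large and use the first assertion of Lemma 11. Otherwise Lemma 2 lets us choose $y$ with $\Phi(y)>0$ and $2\varphi_J(y)\notin\mathcal E$. Then use the second assertion. ∎

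## 7. Proof of the theorem

We first describe an orbit segment that ends near a horizontal mirror. Suppose that $a^jx_*\in\Sigma$ and that $(a^jx_*,c)$ is clear. For index $n$, the point $x_*$ is understood to move with the lattice. Put $w=x-x_*$.

On the region $|w|<\frac12\delta|a|^{-j}$, $|a^jy-c|<3\delta$, the map $h^j\pi_n$ is given in $(u,y)$-coordinates by
$$(w,y)\longmapsto(a^{2j}w^2+E_1,\ a^jy+E_2).\tag{4}$$
Lipschitz bounds on $\mathbb P^k$ give a constant $C_1\ge|a|^2$ such that, as long as $C_1^j\eta$ is small,
$$E,\ D_{w,y}E=O(C_1^j\eta),\qquad \partial_\lambda E=O(C_1^j).$$
For fixed $j$, formula (2) and its analogue for $\partial_\lambda$ give
$$E_1/\eta\to2a^{2j}\,wY_j^x,\qquad \partial_\lambda E_1\to2a^{2j}\,w\widetilde Y_j^x.\tag{5}$$
All these functions are holomorphic across $w=0$, so the convergence holds there too.

### Step 1. Plaques exist

Let $J=\{x=x_*\}$ be the wall of Lemma 3. By Lemma 2, $\widetilde\varphi_J$ is essentially unbounded. Take a typical $y_*\in J$ with $\widetilde\varphi_J(y_*)\ne0$, a large clear time $j$, and $c=a^jy_*$.

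Since $J\not\subset M$, the map $\pi_n$ is locally invertible near $w=0$ in (4). By the implicit function theorem, the critical set of (4) is a hypersurface $w=O(\eta)$. With $\lambda=\sigma_n\tau$, its image is a $u$-graph. By (5),
$$u/\eta\to2a^{2j}r_j(y'/a^j),\qquad \partial_\tau u/\sigma_n\to2a^{2j}\widetilde r_j(y'/a^j),$$
where $r_j$ and $\widetilde r_j$ are the residues along $J$.

Let $j=j_n\to\infty$ slowly through clear times, and use (U). The hypotheses of Lemma 12 hold with $s_n=\sigma_n/\eta_n$ and $\Phi=|\widetilde\varphi_J|$. After passing to a subsequence, we therefore have $S_n>0$ and
$$\sigma_n=o(\eta_nS_n).\tag{6}$$

### Step 2. A nearly maximal plaque can be enlarged

Choose plaques $\gamma_n$ of sizes $s_n\ge S_n/2$. We shall show that $\limsup S_n/s_n=\infty$, which is absurd.

Pass to a convergent subsequence. By Corollary 9 the limit has slope $<\theta$. By Lemma 10(a), we may assume that it is a constant $x_*$ with $a^lx_*\in\Sigma$ for some $l$. By the definition of a plaque, $a^Rx_*\notin\Sigma$.

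Put $J=\{x=x_*\}$ and $w_n=\gamma_n-x_*$. The image of the plaque under (4) is a $u$-graph satisfying
$$\partial_\tau u=\big(2a^{2j}w_n+\partial_wE_1-D_yu\,\partial_wE_2\big)\partial_\tau w_n+O(C_1^j\sigma_n).\tag{7}$$
Let $\Omega$ be the domain of the plaque with both radii halved. Along a subsequence, one of the following two cases occurs.

**Case A: $\sup_\Omega|w_n|/\eta\to\infty$.**

For $\mu>0$ put $K(\mu)=\min(\mu/\eta,1/\mu)$ and $\rho(\mu)=K(\mu)^{-\varepsilon}$, where $\varepsilon>0$ is a small constant.

Start at a point of $\Omega$ where $|w_n|/\eta\to\infty$. Whenever $|w_n|$ more than doubles within distance $\rho(|w_n|)$, move to such a point. Since $\rho(\mu)\le(\mu/\eta)^{-\varepsilon}+\mu^\varepsilon$ and $w_n\to0$ locally uniformly, the total displacement is $o(1)$.

The process therefore stops at a point $(\tau_*,y_*)$. Put $\mu=|w_n(\tau_*,y_*)|$, $K=K(\mu)$ and $\rho=\rho(\mu)$. Then $K\to\infty$, and $|w_n|\le2\mu$ within distance $\rho$ of this point. On the polydisc of radius $\rho^2$ around it, both $w_n$ and $\partial_\tau w_n$ are constant up to a factor $1+o(1)$.

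Let $j$ be minimal with $|a|^j\rho^2\ge2$. Then $j\to\infty$, and $C_1^j=O(K^{1/10})$ if $\varepsilon$ is small. By (P3), choose a clear centre within distance $1$ of $a^jy_*$. Apply (4), and rescale the $\tau$-disc of radius $\rho^2$ to $\mathbb D$.

Since $\mu\ge K\eta$ and (6) holds, the term $2a^{2j}w_n\partial_\tau w_n$ dominates in (7). We obtain $u$-graphs with distortion $o(1)$, with $\sigma=o(\nu)$, and with
$$\nu\ge c\,\mu s_n\rho^2,\qquad U=O\big(C_1^j(\mu^2+\eta)\big)=o(1).$$
Now $\mu/(\mu^2+\eta)\ge K/2$, so $\nu/U\ge s_nK^{1/2}$ for large $n$. Lemma 11 gives $\limsup S_n/s_n=\infty$.

**Case B: $w_n/\eta$ is bounded on $\Omega$.**

Pass to limits $w_n/\eta\to\psi$ and $\partial_\tau w_n/s_n\to\omega$. The function $\psi$ is bounded and holomorphic on $\Omega$. Also $|\omega|\ge e^{-1}$, and $\log\omega$ has oscillation at most $1$.

For $j\ge l$ write
$$Y_j^x=r_j(y)/w+b(y)+O(w).$$
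The function $b$ does not depend on $j$, because $Y^x$ is odd in the normal coordinate along each horizontal mirror. By Lemma 4(b), $b$ has a pole in the central ball of radius $\delta/4$.

Take a typical $y_*$ in that ball with $\psi(0,y_*)+b(y_*)\neq0$. Almost every point qualifies. For each clear time $j\ge l$, equations (4)–(7) give
$$\frac u\eta\to2a^{2j}r_j(y),\qquad \frac{\partial_\tau u}{\eta s_n}\to2a^{2j}\big(\psi(\tau,y)+b(y)\big)\,\omega(\tau,y),\qquad y=y'/a^j .$$

Choose $\kappa(y_*)\in(0,1/10]$ measurably so that $\log((\psi+b)\omega)(\cdot,y_*)$ has oscillation $<1$ on $|\tau|\le\kappa$. When $|b(y_*)|$ is large we can, and do, take $\kappa=1/10$.

Replace $\tau$ by $\kappa\tau$, and let $j=j_n\to\infty$ slowly through clear times. By (U) and (6), the hypotheses of Lemma 12 hold with
$$\Phi(y_*)=\kappa(y_*)\,\big|(\psi+b)\,\omega\big|(0,y_*).$$
This function is essentially unbounded because $b$ has a pole. Hence $\limsup S_n/s_n=\infty$.

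Both cases contradict $s_n\ge S_n/2$. So no sequence of stable maps converges to $f_0$, and the theorem is proved. ∎
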